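\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{pr}[thm]{Problem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{On cover graphs of bichains and conflict-free colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A colouring of a finite set of points in the plane is conflict-free if, in each axis-parallel rectangle meeting the set, some colour occurs exactly once. We show that the number of colours needed for $n$ points is, in the worst case, $n^{\Theta(1/\log\log n)}$. The same estimate holds for the chromatic number, and for the inverse of the independence ratio, of rectangle Delaunay graphs and of cover graphs of two-dimensional posets. In dimension three the behaviour changes: we describe explicit posets whose cover graphs have chromatic number at least $n^{0.069}$.
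\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a set of $n$ points of $\R^d$, no two of which share a coordinate. The traces on $X$ of axis-parallel boxes are the closed sets of a convex geometry. Its two-element closed sets are the edges of the \emph{Delaunay graph} of $X$. This graph contains the \emph{cover graph}, or Hasse diagram, of the coordinatewise order on $X$. A colouring of $X$ is \emph{conflict-free} if every non-empty closed set has a point whose colour is not repeated in that set.

Conflict-free colourings were introduced by Even, Lotker, Ron and Smorodinsky \cite{ELRS} as a model for frequency assignment. The problem of finding how many colours are needed for rectangles in the plane goes back to that paper and to Har-Peled and Smorodinsky \cite{HS}, who proved that $O(\sqrt n)$ colours suffice. Up to a logarithmic factor, it amounts to finding how small the independence number of a Delaunay graph can be. Matou\v sek and P\v r\'\i v\v etiv\'y \cite{MP} asked the corresponding question for cover graphs of two-dimensional posets, whose chromatic number is unbounded by a theorem of K\v r\'\i\v z and Ne\v set\v ril \cite{KN}.

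Ajwani, Elbassioni, Govindarajan and Ray \cite{AEGR} lowered the number of colours to $O(n^{0.382})$. In the other direction, Chen, Pach, Szegedy and Tardos \cite{CPST} showed that the independence number can be $o(n)$. The best bounds known to us are due to Chan and to Jin, Kwan and Lichev.

\begin{thm}\cite{Chan,JKL}\label{known}
Every set of $n$ points in the plane has a conflict-free colouring with $O(n^{0.368})$ colours, so its Delaunay graph has an independent set of size $\Omega(n^{0.632})$. For $n$ uniformly random points in a square, the independence numbers of the Delaunay graph and of the cover graph are typically of order $n\log\log n/\log n$.
\end{thm}

This leaves open whether the number of colours grows like a power of $n$ or like a power of $\log n$. We prove that neither is the case. The answer is
\[
n^{\Theta(1/\log\log n)}.
\]
We do not determine the constant in the exponent.

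Our terminology follows the treatment of convex geometries by Adaricheva and Pouzet \cite{AP}. They represent an algebraic convex geometry of finite join-dimension by a \emph{multichain}, that is, by finitely many linear orders on one set, extending the finite case of Edelman and Jamison \cite{EJ}. They then record in a vector the behaviour of each pair in all the orders, and use Galvin's partition theorem to reach a subset on which the orders coincide with, or are opposite to, a few standard ones. One step of our argument resembles this, with vectors attached to single points. The resulting homogeneous set splits, at every scale, into cells on which the two coordinate orders are opposite.

In section \ref{large} we count these cells and obtain, in Theorem \ref{upper}, an independent set of size $n^{1-O(1/\log\log n)}$ in the cover graph of every two-dimensional poset.

Section \ref{three} shows that nothing similar holds in dimension three. Theorem \ref{dim3} gives explicit posets whose cover graphs have independence number $O(n^{0.931})$. Cover graphs with polynomially large chromatic number were first built by Suk and Tomon \cite{ST}, with no restriction on the dimension. In a fixed dimension $d$, the best lower bound on the chromatic number that we know of is $(\log n)^{d-1+o(1)}$, see \cite{JKL}.

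In section \ref{small} we bring this construction down to the plane by repeated random sparsification, and Theorem \ref{lower} shows that Theorem \ref{upper} is sharp up to the constant. The consequences for colourings are gathered in Theorem \ref{main} of section \ref{colour}.

\section{Preliminaries}

All posets and graphs are finite. We write $[N]:=\{1,\dots,N\}$, and $\log$ is the logarithm in base $2$. The word \emph{independent} is always used in the sense of graphs. The independence number and the chromatic number of a graph $G$ are $\alpha(G)$ and $\chi(G)$.

As in \cite{AP}, a \emph{multichain} $M:=(X,\leq_1,\dots,\leq_d)$ is a set with $d$ linear orders, and it is a \emph{bichain} when $d=2$. The intersection of these orders is a poset $P(M)$, and the posets obtained in this way are those of \emph{dimension} at most $d$. The \emph{cover graph} $H(P)$ of a poset $P$ joins $u$ and $v$ when $u<v$ and no $w$ satisfies $u<w<v$. We denote by $h_d(n)$ the least value of $\alpha(H(P))$ over the $n$-element posets of dimension at most $d$.

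A \emph{box} of $M$ is a set $J_1\cap\dots\cap J_d$, where $J_i$ is an interval of $(X,\leq_i)$. In the notation of \cite{AP}, the boxes form the convex geometry $C(M')$, where $M'$ consists of the $d$ orders and their duals. The \emph{Delaunay graph} $D(M)$ has the two-element boxes as edges. Replacing each element by the vector of its ranks, we recover the point sets of the introduction.

\begin{lm}\label{basic}
\begin{enumerate}
\item $H(P(M))$ is a subgraph of $D(M)$. If $M$ is a bichain, then $D(M)$ is the union of the cover graphs of $\leq_1\cap\leq_2$ and $\leq_1\cap\geq_2$.
\item If $Q$ is a subposet of $P$, then every independent set of $H(Q)$ is independent in $H(P)$.
\item If $d\geq 2$ and $h_d(m)\leq m/\rho$, then $h_d(n)\leq 2n/\rho$ for every $n\geq m$.
\end{enumerate}
\end{lm}
\begin{proof}
If $u<v$ in $P(M)$, the least box containing $u$ and $v$ is the interval $[u,v]$ of $P(M)$. In a bichain, two distinct elements are comparable in one of the two orders named in (1). This gives (1). A cover of $P$ with both ends in $Q$ is a cover of $Q$, which gives (2). For (3), take the disjoint sum of $\lceil n/m\rceil$ copies of an extremal poset. It has dimension at most $d$, and (2) allows us to delete the surplus elements.
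\end{proof}

We identify a set $I\subseteq A\times B$ with its $0$--$1$ matrix, and write $\|I\|$ for the Euclidean operator norm. On non-negative matrices this norm is monotone in the entries. For $S\subseteq A$ and $T\subseteq B$ we have
\begin{equation}\label{mix}
|I\cap(S\times T)|\leq\|I\|\sqrt{|S||T|}.
\end{equation}
We need a standard weak converse; sharper ones appear in \cite{BL}.

\begin{lm}\label{levels}
Let $|A|,|B|\leq N$. If $|I\cap(S\times T)|\leq\lambda\sqrt{|S||T|}$ for all $S\subseteq A$ and $T\subseteq B$, then $\|I\|\leq(1+\ln N)\lambda$.
\end{lm}
\begin{proof}
Let $f$ be a non-negative unit vector, with entries $f_1\geq f_2\geq\cdots$ followed by zeros. It is a non-negative combination of indicator vectors normalized to length one, with coefficients $(f_i-f_{i+1})\sqrt i$. Their sum is
\[
\sum_i f_i(\sqrt i-\sqrt{i-1})\leq\sum_i f_i/\sqrt i\leq\sqrt{1+\ln N}.
\]
Now $\|I\|=f^{\top}Ig$ for some non-negative unit vectors $f,g$. Expand both in this way.
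\end{proof}

Apart from elementary facts, the only result we use without proof is the matrix Bernstein inequality.

\begin{thm}\cite[Theorem 1.6]{Tropp}\label{bernstein}
Let $Z_1,\dots,Z_m$ be independent random real $N\times N$ matrices with $\Ex Z_i=0$ and $\|Z_i\|\leq R$. Suppose that $\sum_i\Ex Z_iZ_i^{\top}$ and $\sum_i\Ex Z_i^{\top}Z_i$ have norm at most $v$. Then, for $t>0$,
\[
\Pr\Big(\Big\|\sum_i Z_i\Big\|\geq t\Big)\leq 2N\exp\Big(-\frac{t^2/2}{v+Rt/3}\Big).
\]
\end{thm}

\section{Large independent sets in dimension two}\label{large}

This section is devoted to the following result.

\begin{thm}\label{upper}
There is a constant $C$ such that $h_2(n)\geq n^{1-C/\log\log n}$ for all large $n$.
\end{thm}

We begin with a lemma on real sequences $\varphi_0,\dots,\varphi_{r-1}$. An interval $W$ of indices is \emph{$\theta$-monotone} if it has an endpoint $p$, its \emph{pivot}, such that
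\[
\varphi_j\leq\varphi_\ell+\theta\quad\text{whenever $\ell\in W$ and $j$ lies between $p$ and $\ell$, ends included.}
\]
The quantity maximized in the next proof is a discrete form of the truncated variation of \cite{Loch}.

\begin{lm}\label{sequence}
Suppose that $\sum_j\max(\varphi_j-\varphi_{j+1},0)\leq V$. Let $b>0$ and let $m\geq 1$ be an integer. Then, for some $\theta\in\{2b,4b,\dots,2^mb\}$, the set of indices is the union of at most $1+4V/(m\theta)$ intervals which are $\theta$-monotone.
\end{lm}
\begin{proof}
For $\theta>0$, let $F(\theta)$ be the maximum of $\sum_{s=1}^{\nu}(\varphi_{i_s}-\varphi_{j_s}-\theta)$ over all $\nu\geq0$ and all indices $i_1\leq j_1\leq i_2\leq\dots\leq j_\nu$. Then $0\leq F(\theta)\leq V$. Fix an optimal family, consisting of $\nu(\theta)$ intervals $[i_s,j_s]$. Using the same family for $\theta/2$, we get
\[
F(\theta/2)\geq F(\theta)+\nu(\theta)\theta/2 .
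\]
Summing over the $m$ allowed values of $\theta$, we find one with $\nu(\theta)\leq 2V/(m\theta)$.

The indices are covered by the $\nu(\theta)$ chosen intervals and the $\nu(\theta)+1$ gaps before, between and after them, taken with their endpoints. If $i<j$ lie in one gap, then $\varphi_i\leq\varphi_j+\theta$, since otherwise adding $[i,j]$ improves the family. So the left end of a gap is a pivot. If $i<j$ lie in $[i_s,j_s]$, then $\varphi_j\leq\varphi_i+\theta$, since otherwise replacing $[i_s,j_s]$ by $[i_s,i]$ and $[j,j_s]$ improves the family. So $j_s$ is a pivot of $[i_s,j_s]$.
\end{proof}

Divisions into strips and monotone subsequences are also used in \cite{AEGR,Chan}. The gain here comes from comparing many scales at once, by means of Claim \ref{subadd} below.

\begin{proof}[Proof of Theorem \ref{upper}]
Let $P:=P(M)$, where $M:=(X,\leq_1,\leq_2)$ has $n$ elements. Let $x(u),y(u)\in\{0,\dots,n-1\}$ be the ranks of $u$ in the two orders. Set
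\[
k:=\lceil\log n\rceil,\qquad r:=\lceil k^{1/3}\rceil,\qquad b:=\lceil k/r\rceil,\qquad B:=2^b .
\]
Then $B^r\geq n$ and $rb\leq 2k$. For large $n$ we also have $(k+1)^r\leq B$ and $5r^2\leq B$.

For $0\leq j\leq r$, the \emph{$j$-columns} are the fibres of the map $u\mapsto\lfloor x(u)/B^j\rfloor$. The $0$-columns are singletons, and $X$ is the only $r$-column. The \emph{level} of an edge of $H(P)$ is the largest $\ell$ such that its ends lie in different $\ell$-columns. Thus $0\leq\ell<r$.

For $j<r$, let $g_j(u)$ be the least value of $y(w)-y(u)$ over the elements $w>u$ of $P$ in the $j$-column of $u$. If there is no such $w$, let $g_j(u):=n$. Note that $g_j(u)$ does not increase with $j$. Attach to $u$ the vector $(\lfloor\log g_j(u)\rfloor)_{j<r}$. There are at most $B$ such vectors, so one of them, say $t_0\geq\dots\geq t_{r-1}$, is shared by all elements of a set $S_0$ with $|S_0|\geq n/B$.

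For $i\leq j<r$, the \emph{$(i,j)$-cells} of a subset of $S_0$ are the non-empty fibres, on that subset, of
\[
u\mapsto\big(\lfloor x(u)/B^i\rfloor,\ \lfloor y(u)/2^{t_j}\rfloor\big).
\]
A $(j,j)$-cell is called a \emph{$j$-cell}. Since $t_j\leq t_i$, the $(i,j)$-cells are exactly the non-empty intersections of an $i$-cell with a $j$-cell.

We make the set homogeneous once more. Attach to $u\in S_0$ the vector whose $j$-th entry is the integer part of the logarithm of the size of its $j$-cell in $S_0$. One such vector $(s_j)_{j<r}$ is shared by all elements of a set $S\subseteq S_0$ with $|S|\geq n/B^2$. From now on, cells are cells of $S$. Let $c_{ij}$ be the number of $(i,j)$-cells and $c_j:=c_{jj}$. Distinct $j$-cells lie in distinct $j$-cells of $S_0$, whose sizes belong to $[2^{s_j},2^{s_j+1})$. Hence $c_j2^{s_j}\leq n$, and
\begin{equation}\label{cellsize}
\text{every $j$-cell has at most $2n/c_j$ elements.}
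\end{equation}

\begin{claim}\label{anti}
Every $j$-cell is an antichain of $P$. That is, $\leq_1$ and $\leq_2$ are opposite on it.
\end{claim}
If $u<v$ were in one $j$-cell, we would have $g_j(u)\leq y(v)-y(u)<2^{t_j}\leq g_j(u)$.

\begin{claim}\label{near}
For $u\in S$, the elements of $S$ joined to $u$ by an edge of level $\ell$ lie in at most $5B$ of the $\ell$-cells.
\end{claim}
Let $v<v'$ be a cover of level $\ell$, with $v,v'\in S$. We check that $y(v')-y(v)<g_\ell(v)$. Otherwise there is $w>v$ in the $\ell$-column of $v$ with $y(w)\leq y(v')$. This column precedes the one of $v'$, so $x(w)<x(v')$. Then $v<w<v'$, a contradiction. It follows that the ends of an edge of level $\ell$ differ in $y$ by less than $2^{t_\ell+1}$. They also lie in one $(\ell+1)$-column. Given one end, this leaves at most $B$ choices of an $\ell$-column and $5$ values of $\lfloor y/2^{t_\ell}\rfloor$ for the other.

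\begin{claim}\label{subadd}
If $i<j$, then $c_i\leq c_{ij}\leq B(c_{i+1}+\dots+c_j)$.
\end{claim}
The first inequality holds because the $(i,j)$-cells refine the $i$-cells. Let $i\leq l\leq j$ and consider one $l$-cell. The $(i,l)$-cells divide it into intervals of $\leq_1$. The $(l,j)$-cells divide it into intervals of $\leq_2$, and by Claim \ref{anti} these are intervals of $\leq_1$ too. The $(i,j)$-cells inside it form the common refinement of these two partitions. Two partitions of a chain into $a$ and $a'$ intervals have a common refinement with fewer than $a+a'$ parts. Summing over the $l$-cells, we obtain
\[
c_{ij}\leq c_{il}+c_{lj}.
\]
Therefore $c_{ij}\leq\sum_{i\leq l<j}c_{l,l+1}$. Finally $c_{l,l+1}\leq Bc_{l+1}$, since an $(l+1)$-cell meets at most $B$ of the $l$-columns. This proves the claim.

\smallskip
Call an $(i,j)$-cell \emph{small} if it has fewer than $|S|/(2r^2c_{ij})$ elements. Let $S'$ be the set of elements of $S$ which belong to no small cell. There are at most $r^2$ pairs $i\leq j$, so $|S'|\geq|S|/2\geq n/(2B^2)$. An $(i,j)$-cell which meets $S'$ has at least $2n/(B^3c_{ij})$ elements.

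Set $\varphi_j:=\log c_j$. By Claim \ref{subadd}, $\varphi_j-\varphi_{j+1}\leq b$. So Lemma \ref{sequence} applies with $V:=2k$ and $m:=\lfloor(\log k)/6\rfloor$. It gives a number $\theta$ and a cover of $\{0,\dots,r-1\}$ by $\omega$ intervals, all $\theta$-monotone, where
\begin{equation}\label{windows}
2b\leq\theta\leq bk^{1/6},\qquad \omega\leq 1+\frac{8k}{m\theta}.
\end{equation}
Let $W$ be one of these intervals and $p$ its pivot. A \emph{$W$-neighbour} of $u\in S'$ is an element of $S'$ joined to $u$ by an edge whose level is in $W$.

\begin{claim}\label{few}
The $W$-neighbours of $u$ lie in at most $\Delta:=B^62^\theta$ of the $p$-cells, and none lies in the $p$-cell of $u$.
\end{claim}
The second assertion follows from Claim \ref{anti}. Let $\ell\in W$, $i:=\min(\ell,p)$ and $j:=\max(\ell,p)$. By Claim \ref{subadd} and the definition of a pivot, $c_{ij}\leq rB2^\theta c_\ell$; this is trivial when $i=j$. By \eqref{cellsize}, an $\ell$-cell contains at most $B^3c_{ij}/c_\ell\leq rB^42^\theta$ of the $(i,j)$-cells which meet $S'$. Each of them lies in one $p$-cell. Using Claim \ref{near} and summing over $\ell\in W$, we get at most $5r^2B^52^\theta\leq\Delta$ cells, as claimed.

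\smallskip
For each of the $\omega$ intervals $W$, with pivot $p$, mark each $p$-cell for $W$ with probability $1/(2\Delta)$, all choices being independent. Retain $u\in S'$ if, for every $W$, the $p$-cell of $u$ is marked for $W$ and no $p$-cell containing a $W$-neighbour of $u$ is marked for $W$. Every edge has its level in some $W$, so the retained elements form an independent set. By Claim \ref{few}, each $u\in S'$ is retained with probability at least $(4\Delta)^{-\omega}$. Since $\log(4\Delta)=\theta+6b+2\leq5\theta$, we conclude from \eqref{windows} that
\[
\log\frac{n}{\alpha(H(P))}\leq 2b+1+5\theta\omega\leq 2b+1+5bk^{1/6}+\frac{40k}{m}=O\Big(\frac{k}{\log k}\Big).\qedhere
\]
\end{proof}

\section{Lexicographic products and dimension three}\label{three}

In our constructions, one order reads a word from left to right and another reads a related word from right to left. The next lemma is adapted to this situation.

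Let $A,B$ be finite sets and $I\subseteq A^K\times B^K$. Fix an index $i\in[K]$, and fix values of $x_1,\dots,x_{i-1}$ and of $y_{i+1},\dots,y_K$. The pairs $(x_i,y_i)$ which occur in members $(x,y)$ of $I$ having these values form a subset of $A\times B$. We call it a \emph{section} of $I$. Conditioning on the past of one word and the future of the other is a device from information theory, see Csisz\'ar and K\"orner \cite{CK}.

\begin{lm}\label{product}
If every section of $I$ has norm at most $\lambda$, then $\|I\|\leq\lambda^K$.
\end{lm}
\begin{proof}
Let $U_i$ be the following $0$--$1$ matrix, with rows indexed by $A^i\times B^{K-i}$ and columns by $A^{i-1}\times B^{K-i+1}$. It has a $1$ in row $(x_1,\dots,x_i,y_{i+1},\dots,y_K)$ and column $(x_1,\dots,x_{i-1},y_i,\dots,y_K)$ for each $(x,y)\in I$, and zeros elsewhere. This matrix is a direct sum of sections, so $\|U_i\|\leq\lambda$. The product $U_K\cdots U_1$ is non-negative, and its entry $(x,y)$ is at least $1$ for every $(x,y)\in I$. Hence $\|I\|\leq\|U_K\cdots U_1\|\leq\lambda^K$.
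\end{proof}

\begin{thm}\label{dim3}
For every $K\geq1$ there is a poset $P$ of dimension at most $3$ with $8^K$ elements such that $\alpha(H(P))\leq(4\sqrt3)^K$. Consequently, $h_3(n)\leq 3n^{0.931}$ for all $n\geq8$.
\end{thm}
\begin{proof}
Let $A:=\{0,1,0',1'\}$ be the poset whose only strict relations are $0<1$ and $0'<1'$. Let $B$ be the chain $00<01<10<11$. Let $E\subseteq A\times B$ consist of the eight pairs $(i,ij)$ and $(j',ij)$, for $i,j\in\{0,1\}$. As a bipartite graph, $E$ is the cycle
\[
0,\ \ 00,\ \ 0',\ \ 10,\ \ 1,\ \ 11,\ \ 1',\ \ 01.
\]
Let $X:=E^K$, regarded as a subset of $A^K\times B^K$. We define three linear orders on $X$. The order $\leq_1$ compares the words $x_1\cdots x_K$ lexicographically, with the letters ordered as $0,1,0',1'$. The order $\leq_2$ does the same with the letters ordered as $0',1',0,1$. Ties are broken arbitrarily in $\leq_1$, and in the opposite way in $\leq_2$. The order $\leq_3$ compares the words $y_K\cdots y_1$ lexicographically, with ties broken arbitrarily. Let $P$ be the intersection of the three orders.

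\begin{claim}\label{module3}
If distinct $u,w\in X$ agree on $x_1,\dots,x_i$ and on $y_{i+1},\dots,y_K$, then they are incomparable in $P$.
\end{claim}
If their words $x$ are equal, this follows from the rule for ties. Otherwise these words first differ at some $j>i$. The two letters there are the two neighbours of $y_j$ in $E$. One is primed and the other is not, so $\leq_1$ and $\leq_2$ disagree on $u,w$.

\begin{claim}\label{cover3}
Suppose that $u,v\in X$ agree on $x_1,\dots,x_{i-1}$ and on $y_{i+1},\dots,y_K$, that $x_i(u)<x_i(v)$ in $A$, and that $y_i(u)<y_i(v)$ in $B$. Then $v$ covers $u$.
\end{claim}
Clearly $u<v$. Let $u\leq w\leq v$. Using $\leq_1$ and $\leq_3$, we see that $w$ shares $x_1,\dots,x_{i-1}$ and $y_{i+1},\dots,y_K$ with $u$ and $v$. The letters $x_i(u)$ and $x_i(v)$ are consecutive in the list $0,1,0',1'$, so $x_i(w)$ is one of them. By Claim \ref{module3}, $w=u$ or $w=v$.

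\smallskip
Let $I$ be independent in $H(P)$, and let $J\subseteq E$ be a section of $I$. By Claim \ref{cover3}, $J$ contains no two pairs of which one is strictly below the other in both coordinates. In particular, $J$ does not use both vertices $0$ and $1$. So it is contained in one of the paths
\[
10,\ 0',\ 00,\ 0,\ 01,\ 1',\ 11\qquad\text{and}\qquad 00,\ 0',\ 10,\ 1,\ 11,\ 1',\ 01 .
\]
In each path, the second edge is strictly below the fifth in both coordinates, so $J$ omits one of them. Thus the components of $J$ are paths with at most five vertices, and $\|J\|\leq2\cos(\pi/6)=\sqrt3$. Lemma \ref{product} and \eqref{mix} give $|I|\leq(\sqrt3)^K4^K$.

For the last assertion, choose $K$ with $8^K\leq n<8^{K+1}$. Then $(2/\sqrt3)^K\geq(n/8)^{0.069}$, and Lemma \ref{basic}(3) applies.
\end{proof}

\section{Small independent sets in dimension two}\label{small}

We now prove the counterpart of Theorem \ref{upper}.

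\begin{thm}\label{lower}
There is a constant $c>0$ such that $h_2(n)\leq n^{1-c/\log\log n}$ for all large $n$.
\end{thm}

In section \ref{three}, the order $\leq_2$ served only to produce the antichains of Claim \ref{module3}. With two orders, we obtain such antichains by inserting extra letters in the words and keeping a sparse random subset. The extra letters are too expensive if there are many factors. So we take a bounded number of factors and iterate. This alternation of powering and degree reduction is reminiscent of the construction of expanders in \cite{RVW}, and we use random translations in the spirit of \cite{AR}. The property preserved by the iteration is the following.

\begin{df}
An \emph{array} is a set $E\subseteq[N]\times[N]$. The graph $\Gamma(E)$ on $E$ joins $(x,y)$ and $(x',y')$ when $x<x'$, $y<y'$, and the closed rectangle $[x,x']\times[y,y']$ contains no third point of $E$. Let $\Delta$ be a positive integer and $\delta,\gamma>0$. The array has \emph{type} $(N,\Delta,\delta,\gamma)$ if:
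\begin{enumerate}
\item each row and each column contains at most $\Delta$ points of $E$;
\item $|E|\geq\delta\Delta N$;
\item $\|I\|\leq\gamma\Delta$ for every independent set $I$ of $\Gamma(E)$.
\end{enumerate}
\end{df}

Order $E$ lexicographically by $(x,y)$, and also by $(y,x)$. The edges of $\Gamma(E)$ are covers in the poset of this bichain. So, by \eqref{mix}, an array of type $(N,\Delta,\delta,\gamma)$ shows that
\begin{equation}\label{ratio}
h_2(|E|)\leq\gamma\Delta N\leq(\gamma/\delta)|E|.
\end{equation}

\begin{exm}\label{base}
Let $E_0:=[3]^2\setminus\{(1,2),(2,1),(3,3)\}$. As a bipartite graph, it is a cycle of length six. The points $(1,1)$ and $(2,2)$ are adjacent in $\Gamma(E_0)$. An independent set omits one of them, so it is contained in a path with six vertices, whose norm is $2\cos(\pi/7)$. Hence $E_0$ has type $(3,2,1,\cos(\pi/7))$.
\end{exm}

\begin{prop}\label{step}
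There is an absolute constant $q_*$ with the following property. Let $E$ have type $(N,\Delta,\delta,\gamma)$, with $\gamma\leq\delta$. Let $K\geq2$ and $q\geq q_*$ be integers, and set
\[
p:=q^2\Delta^K,\qquad N':=q\big((K+1)pN\big)^K,\qquad \varepsilon:=q^{-1/8}.
\]
If $\varepsilon\leq\gamma^K$ and $\ln N'\leq1/\varepsilon$, then there is an array of type
\[
\Big(N',\ q,\ \frac{\delta^K}{20K},\ (1+\ln N')\gamma^K\Big).
\]
\end{prop}
\begin{proof}
Set $L:=\ln N'$ and note that $K\leq L\leq1/\varepsilon$. Taking $q_*$ large, we may assume that $\varepsilon$ is as small as needed.

A \emph{candidate} is a tuple $u=(a,b,x,y,s)$, where $a,b\in[q]$, $s\in[Kp]^K$, and $x,y\in[N]^K$ satisfy $(x_i,y_i)\in E$ for all $i$. For each pair $(a,b)$, choose a vector $\sigma(a,b)\in[p]^K$ uniformly and independently. Put $t:=\sigma(a,b)-s$, and give $u$ the two coordinates
\[
\xi(u):=(a,x_1,s_1,\dots,x_K,s_K),\qquad \eta(u):=(b,y_K,t_K,\dots,y_1,t_1).
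\]
Let $\mathcal X$ be the set of all words of the first form with $s_i\in[(K+1)p]$, and $\mathcal Y$ the set of all words of the second form with $-Kp<t_i\leq p$. Ordered lexicographically, they are chains with $N'$ elements, and we identify both with $[N']$. The map $u\mapsto(\xi(u),\eta(u))$ is one-to-one.

Two distinct candidates \emph{clash} if they have the same $a,b,s$ and, for some $j\in\{0,\dots,K\}$, they agree on $x_1,\dots,x_j$ and on $y_{j+1},\dots,y_K$. A candidate clashes with at most $(K+1)\Delta^K$ others. \emph{Select} each candidate with probability
\[
\theta:=\frac1{2(K+1)\Delta^K},
\]
independently of the other candidates and of $\sigma$. \emph{Keep} a selected candidate if it clashes with no selected candidate. The array $E'\subseteq\mathcal X\times\mathcal Y$ consists of the points $(\xi(u),\eta(u))$ for the kept candidates $u$, which we identify with these points.

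\begin{claim}\label{size}
Each row and each column contains at most $q$ points of $E'$, and $\Ex|E'|\geq\delta^KqN'/(17K)$.
\end{claim}
Two distinct candidates with the same $a,b$ clash if they have the same $\xi$ or the same $\eta$. So the block of $E'$ given by a pair $(a,b)$ has at most one point in each row and column. This gives the first assertion. The number of candidates is at least
\[
q^2(\delta\Delta N)^K(Kp)^K=\delta^K\Delta^KqN'\Big(\frac K{K+1}\Big)^K\geq\delta^K\Delta^KqN'/e .
\]
Each is kept with probability at least $\theta/2$, and $4e(K+1)\leq17K$. This gives the second assertion.

\smallskip
For $i\in[K]$, the \emph{$i$-label} of a candidate is the list
\[
\big(i;\ a,b;\ x_1,\dots,x_i;\ y_i,\dots,y_K;\ (s_j)_{j\neq i}\big).
\]
Two $i$-labels are \emph{adjacent} if their pairs $(x_i,y_i)$ are adjacent in $\Gamma(E)$ and all their other entries agree.

\begin{claim}\label{edges}
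Two kept candidates with adjacent $i$-labels are adjacent in $\Gamma(E')$.
\end{claim}
Let $u,v$ be these candidates, with $x_i(u)<x_i(v)$ and $y_i(u)<y_i(v)$. Then $\xi(u)<\xi(v)$ and $\eta(u)<\eta(v)$. Let $w$ be a kept candidate in the closed rectangle they span. It shares the common prefix of $\xi(u),\xi(v)$ and the common prefix of $\eta(u),\eta(v)$. So it has the same $a,b$, the same $x_j,s_j$ for $j<i$, and the same $y_j,s_j$ for $j>i$. Its pair $(x_i,y_i)$ lies in the closed rectangle spanned by those of $u$ and $v$, hence equals one of them. Suppose it is that of $u$; the other case is symmetric. From $\xi(w)\geq\xi(u)$ we get $s_i(w)\geq s_i(u)$. From $\eta(w)\geq\eta(u)$ we get $t_i(w)\geq t_i(u)$, that is, $s_i(w)\leq s_i(u)$. Thus $s(w)=s(u)$. Since $w$ and $u$ do not clash, $w=u$.

\begin{claim}\label{spectral}
With probability at least $1-1/N'$, the matrix $E'$ satisfies $\|E'-\Ex E'\|\leq\varepsilon^2q$.
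\end{claim}
The matrix $E'$ is the sum of its $q^2$ blocks, each extended by zeros. They are independent and have norm at most $1$. Subtract their expectations to get matrices $Z_{ab}$ of norm at most $2$. The matrix $\sum\Ex Z_{ab}Z_{ab}^{\top}$ is block diagonal, with $q$ terms in each block, so its norm is at most $4q$. The same holds for $\sum\Ex Z_{ab}^{\top}Z_{ab}$. By Theorem \ref{bernstein}, applied with the threshold $\varepsilon^2q=q^{3/4}$, the probability of failure is at most $2N'\exp(-\sqrt q/10)$. This is at most $1/N'$, because $L\leq q^{1/8}$.

\smallskip
An \emph{$i$-line} is a subset of $\mathcal Y$ obtained by fixing all letters except $t_i$. Given $T\subseteq\mathcal Y$, let $T_i$ be the set of elements of $T$ whose $i$-line contains fewer than $p/q$ elements of $T$. Set $T^-:=T_1\cup\dots\cup T_K$ and $T^+:=T\setminus T^-$. We treat these two parts separately.

\begin{claim}\label{light}
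If the inequality of Claim \ref{spectral} holds, then for all $S\subseteq\mathcal X$ and $T\subseteq\mathcal Y$,
\[
|E'\cap(S\times T^-)|\leq|S|+\varepsilon^2q\sqrt{|S||T|}.
\]
\end{claim}
It suffices to show, for fixed $S$ and $T$, that the expectation of the left side is at most $|S|$. The word $\xi(u)$ does not depend on $\sigma$, and at most $q\Delta^K|S|$ candidates have $\xi(u)\in S$. Fix one of them, and fix all entries of $\sigma(a,b)$ but the $i$-th. Then $\eta(u)$ is uniformly distributed on $p$ elements of an $i$-line, so it belongs to $T_i$ with probability at most $1/q$. The expectation is therefore at most $q\Delta^K|S|\cdot\theta\cdot K/q\leq|S|$.

\begin{claim}\label{heavy}
With probability at least $1-1/N'$, every independent set $I$ of $\Gamma(E')$ and all $S\subseteq\mathcal X$, $T\subseteq\mathcal Y$ satisfy
\[
|I\cap(S\times T^+)|\leq\tfrac13\gamma^Kq\sqrt{|S||T|}+4L(|S|+|T|).
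\]
\end{claim}
Fix $\sigma$; only the selection is random in what follows. We may suppose $S$ and $T$ non-empty. Call a label \emph{relevant} for $T$ if it is a label of a candidate $u$ with $\eta(u)\in T^+$. The $i$-label of $u$ is determined by the $i$-line of $\eta(u)$, by $a$ and by $x$. For these there are at most $q|T|/p$, $q$ and $\Delta^K$ choices respectively. By the choice of $p$, at most $K|T|$ labels are relevant for $T$.

Let $\mathcal F$ be a set of relevant labels, no two of them adjacent. Let $\mathcal C(S,T,\mathcal F)$ be the set of all candidates $u$, selected or not, such that $\xi(u)\in S$, $\eta(u)\in T$ and the $K$ labels of $u$ belong to $\mathcal F$. We bound its size. For fixed $a,b,s$, consider the set of pairs $(x,y)$ with $(a,b,x,y,s)\in\mathcal C(S,T,\mathcal F)$. Its sections are independent in $\Gamma(E)$. By Lemma \ref{product}, its norm is at most $(\gamma\Delta)^K$. Write $S_{a,s}$ for the set of words in $S$ with given $a,s$, and define $T_{b,t}$ likewise. By \eqref{mix} and the Cauchy--Schwarz inequality,
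\[
|\mathcal C(S,T,\mathcal F)|\leq(\gamma\Delta)^K\sum_{a,b,s}\sqrt{|S_{a,s}|\,|T_{b,\sigma(a,b)-s}|}\leq(\gamma\Delta)^Kq\sqrt{|S||T|}.
\]
So the number $Z$ of selected members of $\mathcal C(S,T,\mathcal F)$ is binomial, with mean $\mu\leq\frac16\gamma^Kq\sqrt{|S||T|}$. Since $\Ex e^Z\leq e^{2\mu}$, we have
\[
\Pr\big(Z\geq2\mu+4L(|S|+|T|)\big)\leq e^{-4L(|S|+|T|)}.
\]
The number of triples $(S,T,\mathcal F)$ with $|S|=m$ and $|T|=m'$ is at most $(N')^{m+m'}2^{Km'}\leq e^{2L(m+m')}$. Hence the displayed event occurs for some triple with probability at most $\sum_{m,m'\geq1}e^{-2L(m+m')}\leq1/N'$.

Suppose it occurs for no triple, and let $I,S,T$ be given. Let $\mathcal F$ be the set of labels of the members of $I\cap(S\times T^+)$. These labels are relevant for $T$, and by Claim \ref{edges} no two are adjacent. Every member of $I\cap(S\times T^+)$ is a selected member of $\mathcal C(S,T,\mathcal F)$. The claim follows.

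\smallskip
We can now choose the array. The conclusions of Claims \ref{spectral} and \ref{heavy} both hold outside an event of probability at most $2/N'\leq2\varepsilon^8$. We always have $|E'|\leq qN'$, and $\delta^K/K\geq\gamma^K/K\geq\varepsilon^2$. By Claim \ref{size}, there is an outcome for which both conclusions hold and
\[
|E'|\geq\Big(\frac{\delta^K}{17K}-2\varepsilon^8\Big)qN'\geq\frac{\delta^K}{20K}\,qN'.
\]
Fix it, and let $I$ be independent in $\Gamma(E')$. By Lemma \ref{levels}, it remains to prove that
\begin{equation}\label{goal}
|I\cap(S\times T)|\leq\gamma^Kq\sqrt{|S||T|}\quad\text{for all $S$ and $T$.}
\end{equation}
If one of $|S|,|T|$ is at most $\varepsilon^2$ times the other, the left side is at most $q\min(|S|,|T|)\leq\varepsilon q\sqrt{|S||T|}$, and \eqref{goal} holds. Otherwise $|S|$ and $|T|$ are at most $\varepsilon^{-1}\sqrt{|S||T|}$. Adding the bounds of Claims \ref{light} and \ref{heavy}, and using $L\leq1/\varepsilon$ and $q=\varepsilon^{-8}$, we get
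\[
|I\cap(S\times T)|\leq\big(\tfrac13\gamma^K+\varepsilon^2+9\varepsilon^6\big)q\sqrt{|S||T|}.
\]
Since $\varepsilon\leq\gamma^K$ and $\varepsilon$ is small, \eqref{goal} holds in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Fix a large integer $K$. Let $(N_0,\Delta_0,\delta_0,\gamma_0):=(3,2,1,\cos(\pi/7))$, the type of Example \ref{base}. For $j\geq1$, set $\Delta_j:=3^{K^j}$ and
\[
N_j:=\Delta_j\big((K+1)\Delta_j^2\Delta_{j-1}^KN_{j-1}\big)^K,\qquad
\delta_j:=\frac{\delta_{j-1}^K}{20K},\qquad
\gamma_j:=(1+\ln N_j)\gamma_{j-1}^K .
\]
We first estimate these numbers. Both $K+1$ and $\Delta_{j-1}^K$ are at most $\Delta_j$. Hence
\[
\ln N_j\leq K\ln N_{j-1}+(4K+1)\ln\Delta_j\leq K\ln N_{j-1}+5K^{j+1},
\]
and so
\begin{equation}\label{Nj}
1+\ln N_j\leq6jK^{j+1}\qquad(j\geq1).
\end{equation}
Put $\rho_j:=\delta_j/\gamma_j$. By \eqref{Nj}, $\ln\rho_j\geq K\ln\rho_{j-1}-\ln(120jK^{j+2})$. Moreover $\ln\rho_0>0.104$. Thus, if $K$ is large enough,
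\begin{equation}\label{rhoj}
\frac{\ln\rho_j}{K^j}\geq0.104-\sum_{i\geq1}\frac{\ln(120iK^{i+2})}{K^i}\geq\frac1{10}\qquad(j\geq0).
\end{equation}

We check that Proposition \ref{step} applies to an array of type $(N_{j-1},\Delta_{j-1},\delta_{j-1},\gamma_{j-1})$ with $q:=\Delta_j$. We have $\gamma_{j-1}\leq\delta_{j-1}$ by \eqref{rhoj}. Since $\gamma_0>0.9>3^{-1/8}$, we have $\gamma_{j-1}^K\geq\gamma_0^{K^j}\geq q^{-1/8}$. Finally, for $K$ large, $q\geq q_*$ and $\ln N_j\leq q^{1/8}$ for all $j\geq1$, by \eqref{Nj}. By induction, there is an array $E_j$ of type $(N_j,\Delta_j,\delta_j,\gamma_j)$ for every $j$.

Given a large $n$, let $j$ be the largest integer with $12jK^{j+1}\leq\ln n$. Then $|E_j|\leq N_j^2\leq n$, $j\leq\ln\ln n$, and
\[
K^j>\frac{\ln n}{12(j+1)K^2}.
\]
By \eqref{ratio}, Lemma \ref{basic}(3) and \eqref{rhoj}, $h_2(n)\leq2n\exp(-K^j/10)$. As $K$ is fixed, this proves the theorem.
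\end{proof}

\section{Delaunay graphs and conflict-free colourings}\label{colour}

Let $\chi_{\mathrm{cf}}(M)$ be the least number of colours in a colouring of the multichain $M$ such that, in every non-empty box, some colour occurs exactly once.

\begin{thm}\label{main}
Consider any one of the five quantities
\[
\frac n{\alpha(H(P(M)))},\qquad\frac n{\alpha(D(M))},\qquad\chi(H(P(M))),\qquad\chi(D(M)),\qquad\chi_{\mathrm{cf}}(M),
\]
and take its maximum over the $n$-element multichains $M$ with $d$ orders.
\begin{enumerate}[(i)]
\item If $d=2$, this maximum is $n^{\Theta(1/\log\log n)}$.
\item If $d\geq3$, it is $\Omega(n^{0.069})$.
\end{enumerate}
\end{thm}
\begin{proof}
A conflict-free colouring is a proper colouring of $D(M)$. With Lemma \ref{basic}(1), this shows that the first quantity is the smallest of the five and the last is the largest. The lower bounds therefore follow from Theorems \ref{lower} and \ref{dim3}. It remains to bound $\chi_{\mathrm{cf}}(M)$ from above for a bichain $M$ on an $n$-element set $X$.

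Let $\rho:=\max_{m\leq n}m/h_2(m)$. By Theorem \ref{upper}, $\rho\leq n^{O(1/\log\log n)}$. Let $Y\subseteq X$. Choose $Y'\subseteq Y$ of size at least $|Y|/\rho$, independent in the cover graph of $\leq_1\cap\leq_2$ on $Y$. Then choose $Y''\subseteq Y'$ of size at least $|Y'|/\rho$, independent in the cover graph of $\leq_1\cap\geq_2$ on $Y'$. By Lemma \ref{basic}, $Y''$ is independent in the Delaunay graph of the bichain induced on $Y$, and $|Y''|\geq|Y|/\rho^2$.

We finish with the procedure of \cite{ELRS,HS}. Start with $Y_1:=X$. Given $Y_i\neq\emptyset$, give colour $i$ to the set $Y_i''$ just constructed, and let $Y_{i+1}:=Y_i\setminus Y_i''$. This uses at most $1+\rho^2\ln n$ colours. Let $R$ be a non-empty box and $i$ the largest colour in it, so that $R\cap Y_i\subseteq Y_i''$. Suppose that $R\cap Y_i$ has at least two elements. Its first two elements for $\leq_1$ form a box of the bichain induced on $Y_i$. This contradicts the independence of $Y_i''$. Hence colour $i$ occurs exactly once in $R$.
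\end{proof}

The upper bound for conflict-free colourings also holds for planar sets in which points share coordinates. Indeed, after a small enough perturbation of the points, every trace of a rectangle is still the trace of a rectangle.

\begin{pr}
Does $\log(n/h_2(n))\cdot\log\log n/\log n$ have a limit? What is the growth exponent of $h_3(n)$?
\end{pr}

\begin{pr}
The boxes of a bichain form a convex geometry of join-dimension at most $4$, and those of Theorem \ref{dim3} form one of join-dimension at most $6$. In an arbitrary $n$-element convex geometry of join-dimension $4$, does the graph of two-element closed sets have chromatic number $n^{o(1)}$?
\end{pr}

\end{document}
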